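# The exceptional primes for Lusztig's character formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a root system with Coxeter number $h$ and $N$ positive roots, we show that the product of all primes at which Lusztig's conjecture fails is at most $\exp(10^7N^{14}h^N)$. This lowers the double logarithm of Fiebig's bound from order $h^3$ to order $h^2\log h$. We also show that the conjecture holds approximately above a singly exponential bound. In the other direction, for $SL_n$ with $n$ large it fails at every prime between $2n$ and $n^{n/5000}$. No singly exponential bound for the exact conjecture exists unless there are only finitely many Mersenne primes.

## 1. Introduction

Let $R$ be an irreducible root system of rank $r$, with Coxeter number $h$ and $N=rh/2$ positive roots. Let $X$ be its weight lattice, $W_f$ its Weyl group, and $W=W_f\ltimes\mathbb ZR$ the affine Weyl group, with simple reflections $S$. The closed fundamental alcove is
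$$A=\{\xi\in X_{\mathbb R}:0\le\langle\xi,\alpha^\vee\rangle\le1\text{ for all }\alpha>0\}.$$

Let $G$ be the simply connected group of type $R$ over $\overline{\mathbb F}_p$, with $p>h$. Lusztig's conjecture, in the form used in [F1], predicts the composition factors of baby Verma modules for $G_1T$:
$$[\hat Z(x\cdot_p0):\hat L(y\cdot_p0)]=p_{w_0x,w_0y}(1)\qquad(x,y\in W).\tag{1}$$
Here $p_{x,y}$ is the periodic polynomial. This form is equivalent to Lusztig's character formula [F3]. Call $p>h$ *exceptional* if (1) fails.

### Previous results

There are finitely many exceptional primes, by Andersen–Jantzen–Soergel [AJS] together with work of Kashiwara–Tanisaki and Kazhdan–Lusztig. The best explicit bound that I know is Fiebig's ([F1, Theorem 1.1(3)], [F2]): every exceptional prime is at most a number $U(\hat w_0)$.

This number is at least $(a!)^a$, where $a$ is the largest number of subexpressions with a common product in a suitable reduced word for $\hat w_0$ [F1, §9.5]. The word has length $l=\sum_{\alpha>0}\operatorname{ht}\alpha$. At most $|W_f|h^r$ elements lie below $\hat w_0$, since their alcoves lie in $W_f\cdot hA$ [F1, §9.1]. Hence $a\ge2^l/(|W_f|h^r)$, and $\log\log U(\hat w_0)$ has order at least $h^3$.

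For lower bounds, Williamson [W1], with an appendix joint with Kontorovich and McNamara, proved that the largest exceptional prime for $SL_n$ grows at least exponentially in $n$. See [BT] for a recent account.

### New results

**Theorem A.** For every $R$,
$$\sum_{p\ \mathrm{exceptional}}\log p\ \le\ 10^7N^{14}h^N .$$
In particular, (1) holds for all $p>\exp(10^7N^{14}h^N)$, and there are at most $10^7N^{14}h^N$ exceptional primes.

The two bounds compare as follows.

| | Fiebig | Theorem A |
|---|---|---|
| $SL_n$: $\log\log$ of the bound | $\ge(\frac{\log2}{3}-o(1))\,n^3$ | $(\frac12+o(1))\,n^2\log n$ |
| $E_8$: $\log$ of the bound | $>10^{700}$ | $<10^{214}$ |

The constants are not optimised, and no improvement is claimed in very small rank.

Theorem A follows from a stronger inequality. Let $L_\lambda$ run over the simple $G_1$-modules in the principal block. Let $d_\lambda$ be the multiplicity of $L_\lambda$ in the baby Verma module $Z(0)$, and let $d^0_\lambda$ be the value predicted by (1). For $\mu\in X$ with $(\mu+\rho)/p\in A$, the translate of $L_\lambda$ to $\mu$ has dimension $p^Nf_\lambda((\mu+\rho)/p)$, where $f_\lambda$ is a polynomial defined in §4. Put
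$$\varepsilon_p=\sum_\lambda(d_\lambda-d_\lambda^0)f_\lambda .$$
Then $\varepsilon_p((\mu+\rho)/p)$ is the proportion of $\dim Z(\mu)$ taken up by composition factors that Lusztig's conjecture does not predict.

**Theorem B.** For $p>2h$, the polynomial $\varepsilon_p$ is nonnegative on $A$. For every $\xi\in A$,
$$\sum_{p>2h}\varepsilon_p(\xi)\log p\ \le\ 9\cdot10^6N^{14}.$$

So the unpredicted proportion is less than $\epsilon$ once $p>\exp(10^7N^{14}/\epsilon)$.

**Theorem C.** A prime $p>2n$ is exceptional for $SL_n$ in each of the following cases.

1. $n$ is sufficiently large and $p\le n^{n/5000}$.
2. $p$ divides $2^M-1$ or $2^M+1$ for some $M\ge1$, and $n\ge800+2400\log_2M$.

Part 1 improves Williamson's exponential growth to superexponential growth. With Theorem A, it places the number of exceptional primes for $SL_n$ between $n^{cn}$ and $n^{n^2/2}$, for some $c>0$ and all large $n$.

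By part 2, if there are infinitely many Mersenne primes, then the largest exceptional prime exceeds $\exp(\exp(cn))$ for infinitely many $n$. Under that hypothesis, the doubly exponential shape of Theorem A is unavoidable.

As in [F2], the upper bound rests on estimating integer minors. The new idea is to use long non-reduced words. In these an exceptional prime divides the minors to a very high power, which cancels the size of the matrices.

## 2. Intersection forms

Let $\mathrm{Fl}$ be the complex affine flag variety of type dual to $R$, with Schubert cells $O_x$ for $x\in W$. This section also applies to the finite flag variety with Weyl group $S_n$.

Let $b_y={}^0b_y$ and ${}^pb_y$ be the Kazhdan–Lusztig and $p$-canonical basis elements, specialised at $v=1$. They lie in $\mathbb RW$. For $a\in\mathbb RW$, write $a=\sum_y m^p_y(a)\,{}^pb_y$. Let $a\mapsto|a|$ be the augmentation $\sum a_xx\mapsto\sum a_x$.

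We use the following standard facts ([JW, §4]; [RW1, Part III] identifies ${}^pb_y$ with the character of a parity sheaf).

* The element ${}^pb_y-b_y$ is a nonnegative combination of the $b_x$ with $x<y$.
* The cone $\mathcal P_p=\sum_y\mathbb R_{\ge0}\,{}^pb_y$ is closed under multiplication.
* If $w_I$ is the longest element of a finite parabolic subgroup $W_I$, then ${}^pb_{w_I}=\sum_{w\in W_I}w$.

For a word $\mathbf s=(s_1,\dots,s_k)$, not necessarily reduced, put $b_{\mathbf s}=(1+s_1)\cdots(1+s_k)$. The Bott–Samelson variety $Y\subset\mathrm{Fl}^k$ consists of the $(g_1,\dots,g_k)$ such that $g_{i-1}$ and $g_i$ lie on a common line of type $s_i$. Here $g_0$ is the base point. Let $\pi:Y\to\mathrm{Fl}$ be the last projection and $F_x=\pi^{-1}(x)$. Over the standard open neighbourhood of $O_x$, the variety $Y$ is a product $O_x\times Y_x$, with $Y_x$ smooth and containing $F_x$.

Intersection in $Y_x$ defines an integral bilinear form on $H_*(F_x;\mathbb Z)$. By [JMW, §3],
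$$\text{its rank in characteristic }p\ge0\text{ is }m^p_x(b_{\mathbf s}).\tag{2}$$

A subexpression $e\in\{0,1\}^k$ has partial products $x_i=s_1^{e_1}\cdots s_i^{e_i}$. The sets
$$Z_e=\{g\in Y:g_i\in O_{x_i}\text{ for all }i\}$$
are the attracting cells of $Y$ for a dominant regular cocharacter. If $x_k=x$, then $Z_e=O_x\times C_e$, where $C_e=Z_e\cap F_x$. The $C_e$ pave $F_x$ by affine spaces, so their closures give a basis of $H_*(F_x;\mathbb Z)$. In this basis the entries of the form are the intersection numbers $\overline{Z_e}\cdot\overline{C_{e'}}$ in $Y$.

## 3. An inequality for arbitrary words

Define the linear functional
$$\delta_p(a)=\sum_ym_y^p(a)\big(|{}^pb_y|-|b_y|\big)=\sum_x\big(m_x^0(a)-m_x^p(a)\big)|b_x|.$$
The two expressions agree because $\sum m^p_y(a)|{}^pb_y|=|a|=\sum m^0_x(a)|b_x|$. The first shows that $\delta_p\ge0$ on $\mathcal P_p$.

**Proposition 3.1.** For every word $\mathbf s$ of length $k\ge1$,
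$$\sum_p\delta_p(2^{-k}b_{\mathbf s})\log p\le k\log(136h^2k^6).$$

*Proof.* Let $\omega_s$ $(s\in S)$ be the affine fundamental weights and $\hat\rho=\sum_s\omega_s$. For a weight $\lambda$, let $\lambda^{(i)}\in H^2(Y)$ be the class of its line bundle, pulled back along $g_i$. Dominant weights give nef classes. The class $H=\sum_i\hat\rho^{(i)}$ embeds $Y$ equivariantly in a projective space $\mathbb P(V)$, through the Segre embedding. All degrees below are taken with respect to $H$.

*Step 1: the degree of $Y$.* Let $\mathbb C^\times$ act through the principal grading. There are $2^k$ fixed points on $Y$, and their tangent weights are nonzero integers.

Up to sign, the weight of $H$ at the fixed point $e$ is $\sum_i\operatorname{ht}(\hat\rho-x_i\hat\rho)$. Now $\hat\rho-x_i\hat\rho$ is the sum of an inversion set with at most $k$ elements. If this set contains the affine root $\alpha+j\delta$, it contains $\alpha+j'\delta$ for $1\le j'\le j$. So $j\le k$, and the root has height at most $(k+1)h$. The weight of $H$ is therefore at most $2hk^3$ in absolute value. Bott's residue formula gives
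$$\deg Y\le(4hk^3)^k.$$

*Step 2: the degrees of the cells.* Suppose the fixed point $e$ has weight $j$ in $V$. Taking limits defines a morphism from $Y\cap(\mathbb P(V_{\ge j})\setminus\mathbb P(V_{>j}))$ to a finite set of fixed points. Hence $Z_e$ is open in the linear section $Y\cap\mathbb P(V_{\ge j})$.

The condition $g_k=x$ is also linear. So $\overline{Z_e}$ and $\overline{C_e}$ are irreducible components of linear sections of $Y$. By Bézout's inequality [Fu, Example 12.3.1], their degrees are at most $\deg Y$.

*Step 3: intersection numbers.* Let $D_i$ be the divisor $\{g_i=g_{i-1}\}$. Write $\omega=\omega_{s_i}$ and $\alpha=\alpha_{s_i}$, and put $E_i=\omega^{(i)}-\omega^{(i-1)}$.

Both $D_i$ and $E_i$ come from the $i$th stage of the tower of $\mathbb P^1$-bundles $Y$, and both have degree one on its fibres. Moreover $E_i|_{D_i}=0$ and $D_i|_{D_i}=\alpha^{(i-1)}$. It follows that the classes $\prod_{i\in J}E_i$ and $\prod_{i\notin J}D_i$, for $J\subset\{1,\dots,k\}$, form Poincaré dual bases. It also follows that
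$$D_i=E_i+\alpha^{(i-1)}=\omega^{(i)}+\omega^{(i-1)}-\sum_{s\ne s_i}|\langle\alpha,\alpha_s^\vee\rangle|\,\omega_s^{(i-1)}.$$

Thus $E_i=P-P'$ with $P$, $P'$ and $2H-P-P'$ nef. Cartan integers are at most $3$ in absolute value, so the same holds for $D_i$ with $4H$ in place of $2H$. For subvarieties $Z,Z'$ of complementary dimension we obtain
$$|Z\cdot Z'|=\Big|\sum_J\int_Z\prod_{i\in J}E_i\int_{Z'}\prod_{i\notin J}D_i\Big|\le6^k\deg Z\deg Z'.$$
So every entry of the form (2) has absolute value at most $(96h^2k^6)^k$.

*Step 4: minors.* Write $m_x^p=m_x^p(b_{\mathbf s})$. Choose a nonzero minor of size $m_x^0\le2^k$ in the form at $x$. By (2), it is divisible by $p^{m_x^0-m_x^p}$ for every $p$. Hadamard's inequality and $96\sqrt2<136$ give
$$\sum_p(m_x^0-m_x^p)\log p\le m_x^0\,k\log(136h^2k^6).$$
Multiply by $|b_x|$ and sum over $x$, using $\sum_xm_x^0|b_x|=2^k$. ∎

For $I\subsetneq S$, put $e_I=|W_I|^{-1}\sum_{w\in W_I}w$. Let $\mathcal C_q$ be the convex hull of the products $e_{I_1}\cdots e_{I_q}$. It lies in $\mathcal P_p$ for every $p$.

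**Corollary 3.2.** If $a\in\mathcal C_q$ and $q\le513N^9$, then
$$\sum_p\delta_p(a)\log p\le1.7\cdot10^6N^{14}.$$

*Proof.* We may assume that $a=e_{I_1}\cdots e_{I_q}$ with every $I_i$ nonempty. For such an $I$ we have $|I|\le N$, and $w_I$ has length at most $N$. In particular $|W_I|\le2^N$.

The element $\kappa_I=|I|^{-1}\sum_{s\in I}(1+s)/2$ acts on $\ell^2(W_I)$ as a positive semidefinite operator. We recall the usual bound on its spectral gap. If $f$ has mean zero, averaging shows that $\|f-wf\|^2\ge2\|f\|^2$ for some $w\in W_I$. Hence $\|f-sf\|^2\ge2\|f\|^2/N^2$ for some $s\in I$, and
$$\langle(1-\kappa_I)f,f\rangle=\frac1{4|I|}\sum_{s\in I}\|f-sf\|^2\ge\frac{\|f\|^2}{2N^3}.$$

Take $j=20N^4$. The coefficient of $w_I$ in $\kappa_I^j$ is then at least $|W_I|^{-1}-e^{-10N}$. This coefficient equals $m^p_{w_I}(\kappa_I^j)$, so
$$\kappa_I^j-(1-2^Ne^{-10N})e_I\in\mathcal P_p\quad\text{for all }p.$$
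Since $513N^92^Ne^{-10N}<\frac12$, multiplying these relations gives
$$\delta_p(a)\le2\,\delta_p(\kappa_{I_1}^j\cdots\kappa_{I_q}^j).$$

The product on the right is a convex combination, independent of $p$, of elements $2^{-k}b_{\mathbf s}$ with $k\le10260N^{13}$. As $h\le2N$, we have $\log(136h^2k^6)\le62+80\log N\le80N$. Proposition 3.1 gives the bound $2\cdot10260\cdot80\,N^{14}$. ∎

## 4. Dimension polynomials

Assume $p>2h$ in this section. Let $\Delta(\xi)=\prod_{\alpha>0}\langle\xi,\alpha^\vee\rangle/\langle\rho,\alpha^\vee\rangle$ be Weyl's dimension polynomial. It takes integer values on $X$. Put $W_{\rm ext}=W_f\ltimes X$, and let $\mathcal H$ be the span of the polynomials $\Delta\circ x$ with $x\in W_{\rm ext}$.

Every $f\in\mathcal H$ is harmonic, has degree at most $N$, and satisfies
$$\int f(\xi+\eta)\,d\nu(\eta)=f(\xi)\tag{3}$$
for each finitely supported $W_f$-invariant probability measure $\nu$. Indeed, it suffices to check this for $\Delta$, which spans the anti-invariant polynomials of degree at most $N$. By (3) and $\Delta(\rho)=1$, the space $\mathcal H$ contains the constant $\sum_{w\in W_f}\Delta(\rho+w\xi)=|W_f|$.

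If a $G$-module $M$ has character $\sum_{x\in W_{\rm ext}}c_x\chi(x\cdot_p0)$ in terms of Weyl characters, put $f_M=\sum_x c_x\,\Delta\circ x$. The character formulas for translation functors $T_0^\mu$ and wall-crossing functors $\Theta_s$ [J, II.7] give
$$\dim T_0^\mu M=p^Nf_M\Big(\frac{\mu+\rho}p\Big),\qquad f_{\Theta_sM}(\xi)=f_M(\xi)+f_M(s\xi).\tag{4}$$
Since $p\nmid[X:\mathbb ZR]$, these functors can be defined by tensoring and projecting to $G_1$-blocks. They therefore also act on $G_1$-modules, with the usual adjunctions.

The simple $G_1$-modules in the principal block are the $L_\lambda=L(\lambda\cdot_p0)$, where $\lambda\in W_{\rm ext}$ and $\lambda\cdot_p0$ is restricted. This index set is independent of $p$. Put $f_\lambda=f_{L_\lambda}$.

Let $v_0$ be the point of $A$ in $\rho+\mathbb ZR$. Let $W_0\cong W_f$ be its stabiliser, and put $b_0=\sum_{w\in W_0}w$ and $e_0=b_0/|W_f|$. Let $\mathcal Y$ be the set of $y\in W$ that are maximal in $W_0y$. We use three known results.

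**(R1)** The projective cover $Q_\lambda$ of $L_\lambda$ has dimension $|W_f|p^Nd_\lambda$. Here $|W_f|d_\lambda$ is the sum over $x$ of the left side of (1), for any $y$ with $\hat L(y\cdot_p0)|_{G_1}=L_\lambda$ [J, II.11]. The left side of (1) is never smaller than the right side ([AJS, pp. 238–239], [F1, §9.4]). Thus $d_\lambda\ge d_\lambda^0$, and $p$ is exceptional exactly when one of these inequalities is strict.

**(R2)** ([AMRW], [RW2, §§1.5–1.6].) The ${}^pb_y$ with $y\in\mathcal Y$ form a basis of $b_0\mathbb RW$. The set $\mathcal Y$ also indexes the indecomposable tilting modules $T_y$ of the principal block whose alcoves lie in $\rho$ plus the dominant cone. The indexing of these alcoves is independent of $p$. If $P$ is the translate of the Steinberg module $\mathrm{St}$ to the principal block, then
$$\Theta_{s_k}\cdots\Theta_{s_1}P\cong\bigoplus_{y\in\mathcal Y}T_y^{\oplus m_y^p(b_0b_{\mathbf s})}.\tag{5}$$

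**(R3)** (Jantzen, Donkin; [J, II.E.9].) We have $T_y|_{G_1}\cong Q_{\lambda_y}^{\oplus\dim T(\nu_y)}$, where $T(\nu_y)$ is the indecomposable tilting module of highest weight $\nu_y$. The index $\lambda_y$ and the dominant weight $\nu_y$ depend only on $y$.

For $a=\sum a_xx\in\mathbb RW$, write $a^*=\sum a_xx^{-1}$ and $f[a]=\sum a_xf(xv_0)$.

**Proposition 4.1.** For $a\in\mathcal C_q$, we have $f_\lambda[a]\ge0$ and $\varepsilon_p[a]\le\delta_p(e_0a^*)$.

*Proof.* By (3), $f_P$ is the constant $|W_f|$. By (4), the module (5) has dimension $p^N|b_0b_{\mathbf s}|$. The elements $b_0b_{\mathbf s}$ span $b_0\mathbb RW$, so $\dim T_y=p^N|{}^pb_y|$. With (R1) and (R3) this gives
$$|{}^pb_y|=|W_f|\,d_{\lambda_y}\dim T(\nu_y).$$

Apply the same identity at a prime so large that (1) holds, the canonical basis element is $b_y$, and $T(\nu_y)$ is the Weyl module $V(\nu_y)$. We get $|b_y|=|W_f|\,d^0_{\lambda_y}\dim V(\nu_y)$. Returning to $p$ and using $\dim V(\nu_y)\le\dim T(\nu_y)$, we find
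$$|{}^pb_y|-|b_y|\ge|W_f|(d_{\lambda_y}-d^0_{\lambda_y})\dim T(\nu_y).\tag{6}$$

Next we count the copies of $Q_\lambda$ in (5). Put $\mu=pv_0-\rho$. By adjunction, their number is
$$\dim\operatorname{Hom}_{G_1}\big(\mathrm{St},\,T_0^\mu\Theta_{s_1}\cdots\Theta_{s_k}L_\lambda\big).$$
Every $G_1$-module in the block of $\mathrm{St}$ is a sum of copies of $\mathrm{St}$, which has dimension $p^N$. By (4), the number is therefore $f_\lambda[b_{\mathbf s}^*]$. By linearity, for all $a\in\mathbb RW$,
$$f_\lambda[a]=\sum_{y:\,\lambda_y=\lambda}m_y^p(b_0a^*)\dim T(\nu_y).\tag{7}$$

If $a\in\mathcal C_q$, then $b_0a^*\in\mathcal P_p$, so every term in (7) is nonnegative. For the second assertion, multiply (6) by $m_y^p(b_0a^*)/|W_f|$, sum over $y$, and use (7). ∎

## 5. Proofs of Theorems A and B

Normalise the short roots to have length one. They generate $\mathbb ZR$ and are its shortest nonzero vectors. The next lemma approximates evaluation at a point of $A$ by a functional $f\mapsto f[a]$.

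**Lemma 5.1.** Let $\ell$ be even, $\xi\in A\cap\frac1\ell\mathbb ZR$ and $t\ge N$. There are $c\ge0$ and $a\in\mathcal C_{2t}$ such that, for all $f\in\mathcal H$,
$$|c\,f[a]-f(\xi)|\le\vartheta\max_{|z-\xi|\le N/\ell}|f(z)|,\qquad\vartheta=\ell^r(2t+2)^N\Big(1-\frac4{N\ell^2}\Big)^{t-N}.$$

*Proof.* Put $\Lambda=\frac1\ell\mathbb ZR$. It contains $v_0$ because $\ell$ is even. Join $\eta\in\Lambda$ to $\eta+\alpha/\ell$ for each short root $\alpha$, and subdivide each edge at its midpoint. Distinct edges have distinct midpoints, because short roots are shortest vectors. The group $W$ acts on the subdivided graph. Run the simple random walk on this graph for $2t$ steps, starting at $\xi$.

For $\eta\in\Lambda$ and $\beta\in R$, we have $\ell\langle\eta,\beta^\vee\rangle\in\mathbb Z$. For $\alpha$ short, we have $|\langle\alpha,\beta^\vee\rangle|\le2$. Hence no reflecting hyperplane strictly separates two adjacent vertices of the subdivided graph, so they lie in a common closed alcove.

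Suppose a vertex lies in $A$ and has stabiliser $W_I$. The distribution after one step from it is $W_I$-invariant and supported in $W_IA$. It is therefore a convex combination of measures $e_I\cdot(\text{point mass in }A)$. By induction and equivariance, the law of the endpoint $\xi_t$ is a convex combination of measures
$$e_{I_1}\cdots e_{I_{2t}}\cdot(\text{point mass in }A).$$
Restrict this law to the orbit $Wv_0=v_0+\mathbb ZR$. We obtain $c\ge0$ and $a\in\mathcal C_{2t}$ such that
$$c\,f[a]=\ell^r\,\mathbb E\big[f(\xi_t)\mathbf 1_{\xi_t\in v_0+\mathbb ZR}\big]=\sum_\chi\mathbb E\big[f(\xi_t)\chi(\xi_t-v_0)\big],$$
where $\chi$ runs over the $\ell^r$ characters of $\Lambda/\mathbb ZR$.

We have $\xi_t=\xi+\eta_1+\dots+\eta_t$ with independent increments. Each $\eta_j$ is $0$ with probability $\frac12$, and is otherwise $\alpha/\ell$ for a uniformly chosen short root $\alpha$. By (3), the trivial character contributes $f(\xi)$.

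Any other $\chi$ is nontrivial on some pair $\pm\alpha/\ell$. So
$$0\le\mathbb E\chi(\eta_j)\le1-\frac{1-\cos(2\pi/\ell)}{2N}\le1-\frac4{N\ell^2}.$$
Expand $f(\xi_t)=\sum_J\partial_Jf(\xi)$, where $\partial_J$ is the iterated finite difference with increments $\eta_j$, $j\in J$. Only sets with $|J|\le N$ contribute, and there are at most $(t+1)^N$ of them. Each term is bounded by $2^N\max_{|z-\xi|\le N/\ell}|f(z)|$ and is independent of at least $t-N$ increments. Taking the expectation over those increments first, and then summing over $J$ and $\chi$, gives the estimate. ∎

**Proof of Theorem B.** Let $t\to\infty$ in Lemma 5.1 and use Proposition 4.1. This shows that $f_\lambda\ge0$ at all rational points of $A$, hence on $A$. By (R1), $\varepsilon_p\ge0$ on $A$.

The sum $\Phi=\sum_{p>2h}\varepsilon_p\log p$ has finitely many nonzero terms, so $\Phi\in\mathcal H$. Let $M$ be its maximum on $A$, attained at $\xi^*$. Take
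$$\ell=8N^3,\qquad t=256N^9,\qquad\tau=\frac1{4N^2}.$$

The alcove $A$ contains the closed ball of radius $1/(2h)$ about $o=\rho/h$. So $(1-\tau)\xi^*+\tau A$ contains a ball of radius $\tau/(2h)=r/(2\ell)$. Such a ball contains a point $\xi\in\frac1\ell\mathbb ZR$. Write $\xi=(1-\tau)\xi^*+\tau\eta$ with $\eta\in A$. Markov's inequality for polynomials on the segment $[\xi^*,\eta]$ gives
$$\Phi(\xi)\ge M-2N^2\tau M=M/2.$$

Since $N/\ell\le1/(2h)$, the ball $|z-\xi|\le N/\ell$ lies in $o+2(A-o)$. By Chebyshev's extremal theorem, a polynomial of degree at most $N$ that is bounded by $M$ on $[0,1]$ is bounded by $6^NM$ at $2$. Applying this on rays from $o$ shows that $|\Phi|\le6^NM$ on the ball. With our parameters,
$$\log(6^N\vartheta)\le N(10.2+12\log N)-\tfrac{255}{16}N^2<-\log4.$$

Apply Lemma 5.1 to $f=1$ and to $f=\Phi$. This gives $c\le\frac54$ and $M/2\le c\,\Phi[a]+M/4$. Finally, $e_0a^*\in\mathcal C_{2t+1}$ and $2t+1\le513N^9$. Proposition 4.1 and Corollary 3.2 give
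$$M\le5\,\Phi[a]\le8.5\cdot10^6N^{14}.\qquad∎$$

**Proof of Theorem A.** Let $p>2h$. Each $f_\lambda$ is harmonic, nonzero, and nonnegative on $A$. By the minimum principle, $f_\lambda(\rho/h)>0$.

For $x\in W_{\rm ext}$ we have $h\cdot x(\rho/h)\in X$, so $h^N\Delta(x(\rho/h))\in\mathbb Z$. Hence $f_\lambda(\rho/h)\ge h^{-N}$. The $d_\lambda^0$ are integers, being the values of $d_\lambda$ at large primes. By (R1), every exceptional $p>2h$ therefore satisfies $\varepsilon_p(\rho/h)\ge h^{-N}$.

By Theorem B, these primes contribute at most $9\cdot10^6N^{14}h^N$ to the sum. The primes $p\le2h$ contribute at most $4h^2\le16N^2$. ∎

## 6. Lower bounds

Fix a prime $p\ge5$ and use coefficients in $\mathbb Z_{(p)}$. Call a symmetric bilinear form *defective* if its rank drops modulo $p$. A form is defective if it has a defective orthogonal direct summand. It is also defective if it is the pullback of a defective form along a surjection.

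Say that $p$ is a *torsion prime for $S_n$* if ${}^pb_w\ne b_w$ for some $w\in S_n$. This property passes from $S_n$ to $S_{n+1}$. By Soergel's theorem ([S]; see also [W1, §7]), a torsion prime $p>2n$ for $S_n$ is exceptional for $SL_n$.

Write $\beta\parallel\beta'=\beta\beta'/(\beta+\beta')$. A *circuit of size $m$* is a sequence $\beta_0=1,\beta_1,\dots,\beta_m$ in which each gate $v\ge1$ has two inputs $i_1(v),i_2(v)<v$, and
$$\beta_v=\beta_{i_1(v)}+\beta_{i_2(v)}\qquad\text{or}\qquad\beta_v=\beta_{i_1(v)}\parallel\beta_{i_2(v)}.$$
We call these *sum gates* and *parallel gates*.

**Theorem 6.1.** If some value in a circuit of size $m$ is not a $p$-adic unit, then $p$ is a torsion prime for $S_{200m}$.

As in [W2], we compute intersection forms from Euler classes on smooth fibres. The grids below were suggested by the Kashiwara–Saito singularity and by the Bruhat intervals of [ELPSW]. The encoding of paths by matchings is Valiant's [V].

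### 6.1. Grids

Take a finite set of *sites* in $\mathbb Z^2$, with sizes $n_v\ge1$ summing to $n$. Draw an edge $v\to v'$ whenever $v'$ is the next site after $v$ in its row or in its column.

Let $\mathcal B=\prod_v\mathrm{Fl}(\mathbb C^{n_v})$. On the factor $v$, let $a_v$ be the first Chern class of the dual of the first line of the flag. Let $z_v$ be the first Chern class of the last quotient line. Put
$$\psi=\prod_{v\to v'}(z_v+a_{v'}).$$

**Lemma 6.2.** If the form $\int_{\mathcal B}\xi\eta\,\psi$ on $H^*(\mathcal B)$ is defective, then $p$ is a torsion prime for $S_n$.

*Proof.* List the sites row by row, and cut $\{1,\dots,n\}$ into corresponding blocks of sizes $n_v$. Let $W_K\subset W_I$ be the parabolic subgroups preserving the blocks and the rows, respectively. Listing column by column similarly gives $W_{K'}\subset W_J$.

Let $d$ map each block of the second list increasingly onto the corresponding block of the first. Then $d$ is minimal in $W_IdW_J$, and
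$$W_I\cap dW_Jd^{-1}=W_K=dW_{K'}d^{-1}.$$
Put $x=w_Kd=dw_{K'}$ and consider the word
$$\mathbf s=\mathbf w_K\ \mathbf c\ \mathbf d\ \mathbf c'\ \mathbf w_{K'}.$$
Here $\mathbf w_K$, $\mathbf d$ and $\mathbf w_{K'}$ are reduced words. The words $\mathbf c$ and $\mathbf c'$ list the elements of $I\setminus K$ and $J\setminus K'$ once each, so their letters correspond to the edges.

Suppose a subexpression has product $x$. Write this product as $ud'u'$, with $u\in W_I$, $d'\le d$ and $u'\in W_J$. Minimality of $d$ forces $d'=d$. The intersection formula above then gives $u\in W_K$ and $u'\in W_{K'}$. So the subexpression omits every letter of $\mathbf c$ and $\mathbf c'$.

At such a letter $s_i$, the partial product $x_i=x_{i-1}$ lies in $W_K$ or in $dW_{K'}$, respectively. Thus $x_is_i>x_i$, and a line of type $s_i$ meets $O_{x_i}$ at most once. Hence $g_i=g_{i-1}$ on all of $F_x$.

It follows that $F_x$ lies in the sub-Bott–Samelson variety $Y'\subset Y$ of the word $\mathbf w_K\mathbf d\,\mathbf w_{K'}$. The image of $Y'$ is $\overline{O_x}$, so $F_x$ is smooth. Its normal bundle in $Y_x$ is the restriction of the normal bundle of $Y'$ in $Y$. This is the sum of the tangent bundles along the lines of type $s_i$, taken over the letters of $\mathbf c$ and $\mathbf c'$.

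Let $L=\prod_vGL_{n_v}$, and let $B$ be the standard Borel subgroup. On $F_x$, the flags before and after $\mathbf d$ have the form $lB$ and $l'dB$ with $l,l'\in L$. Their relative position is $ud$, where $u\in W_K$ is the relative position of $l$ and $l'$ in $\mathcal B$. Since $ud\le d$, we have $u=1$. So both flags define the same point of $\mathcal B$.

This gives a morphism $\phi:F_x\to\mathcal B$. It has degree one, because the three remaining words are reduced. The line bundle attached to the edge $v\to v'$ is Hom from the last quotient line at $v$ to the first line at $v'$. Its class is $-\phi^*(z_v+a_{v'})$.

The intersection form at $x$ is therefore $\pm\int_{F_x}\xi\eta\,\phi^*\psi$. By the projection formula, $H^*(F_x)=\phi^*H^*(\mathcal B)\oplus\ker\phi_*$ is an orthogonal decomposition. So the form is defective, and (2) gives $m^p_x(b_{\mathbf s})\ne m^0_x(b_{\mathbf s})$. ∎

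### 6.2. Products of linear forms

Let $\mathcal A$ be a polynomial ring over $\mathbb Z_{(p)}$ in finitely many variables, modulo their squares. Let $\int$ denote the coefficient of the product of all the variables.

**Lemma 6.3.** Let $g=\sigma_1\cdots\sigma_q\in\mathcal A$, where each $\sigma_j$ is a sum of three distinct variables and every variable occurs. If the form $\int\xi\eta\,g$ on $\mathcal A$ is defective, then $p$ is a torsion prime for $S_{18q}$.

*Proof.* For each $j$, place the following sites:

* a site of size 3 at $(4j,4j)$;
* a site of size 1 at $(4j,4j-1)$;
* sites of size 2 at $(4j\pm1,4j)$, $(4j,4j+1)$ and $(4j+2,4j+1)$.

Assign the columns $4j-1$, $4j+1$, $4j+2$ to the three variables of $\sigma_j$. In each column assigned to the $i$th variable, place one more site of size 2 in row $-i$. The total size is $18q$.

The sites of size 2 form one tree for each variable. The factors of $\psi$ along such a tree multiply to the class of the small diagonal in the corresponding power of $\mathbb P^1$. Restriction to these diagonals is surjective on cohomology. So the form of Lemma 6.2 is pulled back from the form on $\mathcal A\otimes H^*(\mathrm{Fl}(\mathbb C^3))^{\otimes q}$ defined by $\prod_j\psi_j$, where
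$$\psi_j=a(a+u_1)(z+u_2)(z+u_3)\quad\text{if }\sigma_j=u_1+u_2+u_3.$$

On $\mathrm{Fl}(\mathbb C^3)$ we have $\int a^2z=\int az^2=1$. Integrating $\psi_j$ over this factor therefore gives $\sigma_j$.

If $\zeta\in H^{>0}(\mathrm{Fl}(\mathbb C^3))$, the integral of $\zeta\psi_j$ has only terms of degree at least two in $u_1,u_2,u_3$. It is divisible by $\sigma_j$, since $2u_1u_2=\sigma_j(u_1+u_2-u_3)$, and similarly for the other pairs.

Choose a homogeneous basis of $H^*(\mathrm{Fl}(\mathbb C^3))^{\otimes q}$ containing $1$. For each basis element $\zeta\ne1$, the integral of $\zeta\prod_j\psi_j$ over the flag varieties equals $c_\zeta g$ for some $c_\zeta\in\mathcal A$. The elements $\zeta-c_\zeta$ generate over $\mathcal A$ an orthogonal complement to $\mathcal A$. Thus $\mathcal A$, with the form $\int\xi\eta\,g$, is an orthogonal summand. Lemma 6.2 now applies. ∎

### 6.3. Proof of Theorem 6.1

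Truncate the circuit at its first value that is not a unit. The sum of the two inputs to this gate is divisible by $p$, so we may replace the gate by a sum gate. Thus we may assume that $\beta_0,\dots,\beta_{m-1}$ are units and that $0\ne\beta_m\in p\mathbb Z_{(p)}$.

*Step 1: local forms.* To each gate $v$ we attach its own square-zero variables, an element $\gamma_v$, three linear forms $\ell_{v,0},\ell_{v,1},\ell_{v,2}$, and a module $M_v$ with three symmetric forms $P_{v,0},P_{v,1},P_{v,2}$.

For a sum gate, take one variable, and let all three $\ell_{v,c}$ equal it. Put $\gamma_v=1$, $M_v=\mathbb Z_{(p)}\cdot1$ and $P_{v,c}=(1)$.

For a parallel gate, take five variables $t,u,u',w,w'$, and put
$$\gamma_v=(t+u+w)(t+u'+w'),\qquad(\ell_{v,0},\ell_{v,1},\ell_{v,2})=(2t,\ w+w',\ u+u').$$
Let $M_v$ consist of the elements $\xi=x(u-u')+y(w-w')$ with $x,y\in\mathbb Z_{(p)}$. We have
$$\xi^2=-2x^2uu'-2y^2ww'+2xy(u-u')(w-w'),$$
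$$\gamma_v=t(u+u'+w+w')+uu'+ww'+uw'+u'w.$$
Multiplying out gives $\int\xi^2\gamma_v\ell_{v,c}=-4P_{v,c}(\xi,\xi)$, where
$$P_{v,0}(\xi,\xi)=(x+y)^2,\qquad P_{v,1}(\xi,\xi)=x^2,\qquad P_{v,2}(\xi,\xi)=y^2.$$

*Step 2: a sum over paths.* Put $\ell_{0,0}=0$ and
$$\Lambda_j=\ell_{j,0}+\sum_{(v,c):\,i_c(v)=j}\ell_{v,c}\quad(0\le j<m),\qquad g_0=\prod_{v=1}^m\gamma_v\prod_{j=0}^{m-1}\Lambda_j.$$
Consider the form $\int\xi\eta\,g_0$ on $U=M_1\otimes\dots\otimes M_m$. By degree, a term in the expansion of $\prod_j\Lambda_j$ contributes only if it contains exactly one $\ell_{v,c}$ for each $v$.

In such a term, $\Lambda_0$ selects a gate $v$ having $0$ as an input. If $v<m$, then $\Lambda_v$ cannot select $\ell_{v,0}$, so it selects a gate having $v$ as an input. This continues until $m$ is reached. The remaining indices are permuted by a map that never decreases an index, so each remaining $\Lambda_j$ selects $\ell_{j,0}$.

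The contributing terms thus correspond to paths from $m$ down to $0$ along inputs. Up to a unit, the form on $U$ is
$$\Gamma=\sum_{\text{paths}}\ \bigotimes_{v=1}^mP_{v,c(v)}.$$
Here $c(v)=0$ if the path misses $v$, and otherwise $c(v)\in\{1,2\}$ is the input it takes at $v$.

*Step 3: $\Gamma$ is defective.* For $v\le k$, let $\Gamma_v^k$ be the analogous sum over paths from $v$ to $0$, as a form on $U_k=M_1\otimes\dots\otimes M_k$. Then $\Gamma^0_0=(1)$, $\Gamma=\Gamma_m^m$, and
$$\Gamma_v^k=\Gamma_v^{k-1}\otimes P_{k,0}\quad(v<k),\qquad\Gamma_k^k=\Gamma_{i_1(k)}^{k-1}\otimes P_{k,1}+\Gamma_{i_2(k)}^{k-1}\otimes P_{k,2}.$$
We construct by induction a vector $\xi_k\in U_k$ and a functional $\varphi_k$ such that
$$\varphi_k(\xi_k)=1,\qquad\Gamma_v^k(\xi_k,\cdot)=\beta_v\varphi_k\quad\text{for all }v\le k.$$

Start with $\xi_0=1$ and $\varphi_0=\mathrm{id}$. At a sum gate, keep both unchanged. At a parallel gate with input values $\beta',\beta''$, the sum $\beta'+\beta''=\beta'\beta''/\beta_k$ is a unit. In the coordinates $(x,y)$, put
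$$\zeta=\frac{(\beta'',\beta')}{\beta'+\beta''},\qquad\theta(x,y)=x+y.$$
Then $\theta(\zeta)=1$, $P_{k,0}(\zeta,\cdot)=\theta$ and $(\beta'P_{k,1}+\beta''P_{k,2})(\zeta,\cdot)=\beta_k\theta$. So we may take $\xi_k=\xi_{k-1}\otimes\zeta$ and $\varphi_k=\varphi_{k-1}\otimes\theta$.

It follows that $U=\mathbb Z_{(p)}\xi_m\oplus\ker\varphi_m$ is an orthogonal decomposition with $\Gamma(\xi_m,\xi_m)=\beta_m$. Hence $\Gamma$ is defective.

*Step 4: three-term factors.* Write each $\Lambda_j$ as $\tau_1+\dots+\tau_s$, where each $\tau_i$ is the variable of a sum gate, or one of $t$, $u+u'$, $w+w'$. For a new variable $y$, the coefficient of $y$ in $(\tau+y)(y+\tau')$ is $\tau+\tau'$. So, using new variables, we may replace $\Lambda_j$ by
$$(\tau_1+y_1)(y_1+\tau_2+y_2)\cdots(y_{s-1}+\tau_s)$$
without changing the form on $U$. In the same way, replace each four-term factor $y+u+u'+y'$ by $(y+y'+y'')(y''+u+u')$, and likewise for $w+w'$.

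Finally, multiply by $(z_1+z_2+z_3)^3=6z_1z_2z_3$ in three new variables, and pad the shorter factors with $z_1$ and $z_2$. The result $g$ is a product as in Lemma 6.3. Each gate accounts for at most eight factors, so $q\le8m+3\le11m$. The form $\int\xi\eta\,g$ restricts on $U$ to a unit multiple of $\Gamma$.

It remains to show that $U$ is an orthogonal summand of the whole algebra $\mathcal A$. Let $k$ be the number of parallel gates. Each gives an involution $u\leftrightarrow u'$, $w\leftrightarrow w'$ that preserves $g$ and $\int$. The common $(-1)$-eigenspace of these commuting involutions is an orthogonal summand of $\mathcal A$, and $U$ is its part of degree $k$.

The number of variables exceeds $\deg g$ by $2k$, so the form pairs degree $i$ only with degree $2k-i$. Hence $U$ is an orthogonal summand. Lemma 6.3 applies, with $18q\le198m$. ∎

### 6.4. Proof of Theorem C

For $z>1$, put $\kappa(z)=(z+1)/(z-1)$.

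*Part 2.* If $\kappa_i=\kappa(z_i)$, then
$$\kappa(z_1z_2)=(\kappa_1\parallel\kappa_2)+(\kappa_1^{-1}\parallel\kappa_2^{-1}),\qquad\kappa(z_1z_2)^{-1}=(\kappa_1+\kappa_2)\parallel(\kappa_1^{-1}+\kappa_2^{-1}).$$
So if we keep track of both $\kappa(z)$ and its inverse, multiplying two arguments costs six gates. The pair $\kappa(2)^{\pm1}=3^{\pm1}$ costs four gates.

Binary powering therefore computes $(2^M+1)/(2^M-1)$ with at most $4+12\log_2M$ gates. This number is not a $p$-adic unit, so Theorem 6.1 applies.

*Part 1.* Let $K\ge4$ be an integer. First compute all fractions $i/j$ with $1\le i,j\le2K^2$. This takes at most $4K^4$ gates, using $\frac1j=1\parallel\frac1{j-1}$ and $\frac ij=\frac{i-1}j+\frac1j$. This table contains $\kappa(z)$ for all integers $2\le z<2K^2$.

An integer $z\ge2K^2$ can be written as $z=K^2z'+b$, with integers $|b|\le K^2/2$ and $2\le z'\le z/K$. With $c=K^2+b-1$, direct calculation gives
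$$\kappa(z)=\frac{(K-1)^2+b}{c}+\left(\frac{2K}{c}\parallel\Big(\frac{(K-1)^2-b}{c}+\kappa(z')\Big)\right).$$
The three constants are positive, since $(K-1)^2>K^2/2$, and they lie in the table. So each such step costs three gates.

Hence $\kappa(p-1)=p/(p-2)$ is computed by a circuit of size
$$m\le4K^4+\frac{3\log p}{\log K}.$$
Take $K=\lfloor(n/1600)^{1/4}\rfloor$. If $p\le n^{n/5000}$, then $200m\le\frac n2+(0.48+o(1))n\le n$ for large $n$. Theorem 6.1 completes the proof. ∎
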